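\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}

\title{Fractional Brownian motion with deterministic drift:\\ Dahlberg's theorem and the critical drift regularity for hitting distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B^H$ be a fractional Brownian motion in $\R^d$ with arbitrary Hurst index $H\in(0,1)$, let $f$ be a deterministic drift, and let $D$ be a bounded Lipschitz domain. We study the time and the place at which $B^H+f$ first hits $\partial D$. Under a quadratic Carleson condition on $f$, their joint law is equivalent to the product of Lebesgue measure and surface measure, with a density in $L^q$ for some $q>1$. For $f=0$ this extends Dahlberg's theorem on harmonic measure to every $H$. It follows from an $A_\infty$ estimate for moving boundaries, which extends the theorem of Lewis and Murray. Drifts with modulus of continuity $r^H\ell(r)$, with $\ell$ slowly varying, are covered when $\int_0^1\ell(r)^2\,dr/r<\infty$. When this integral diverges, we construct such a drift for which the exit time from a cube has a singular law.
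\end{abstract}

\section{Introduction}

The potential theory of a random path asks two questions: which sets does the path hit, and when and where does it hit them first? For Brownian motion $B$ the answers are capacity and harmonic measure. A central result on the second question is the theorem of Dahlberg \cite{Dah}. If $D$ is a bounded Lipschitz domain, $\tau$ is the exit time from $D$, and $\sigma$ is surface measure, then for $x\in D$ and Borel sets $F\subset\partial D$,
\begin{equation}\label{dahl}
\PP_x\{B(\tau)\in F\}>0\quad\Longleftrightarrow\quad\sigma(F)>0 .
\end{equation}
Adding a drift amounts to moving the boundary. Peres and Sousi \cite{PS} showed that a $1/2$-H\"older drift changes the probability of hitting a set by at most a constant factor. Hitting distributions are more sensitive: Kaufman and Wu \cite{KW} found a $1/2$-H\"older boundary with a singular hitting time. Lewis and Silver \cite{LS} identified the critical modulus of continuity in one space dimension. Lewis and Murray \cite{LM} proved the $A_\infty$ property for moving Lipschitz graphs with half a time derivative in BMO, and Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN} proved the converse. A version of Dahlberg's theorem for the fractional Laplacian appeared recently in \cite{CFR}. These theorems on absolute continuity all rest on the equation associated with a Markov process.

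Fractional Brownian motion $B^H$ with $H\ne1/2$ has no such equation. The first question has nevertheless been studied extensively; see \cite{Xiao,CX,HLX}. In particular, Erraoui and Hakiki \cite{EH} asked how critical the regularity of a drift is. They proved that the hitting estimates valid for $H$-H\"older drifts fail for certain moduli $r^H\ell(r)$ with $\ell$ unbounded and slowly varying. Much less is known about the second question. There are bounds on the Laplace transform of the passage time to a level \cite{DN}, and a well-developed theory of its tail \cite{Mol,AGP,Mon,Sharp}, extended to logarithmic boundaries in \cite{AB}. Wedges were studied heuristically and numerically in \cite{JCM}. Benjamini and Shamov \cite{BS} raised problems on hitting measures for processes other than Brownian motion. We know of no result deciding \eqref{dahl} in Lipschitz domains of dimension $d\ge2$ for any $H\neq1/2$.

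Our first objective is to prove \eqref{dahl} for all $H$ and $d$, and in the presence of a drift. Call a continuous function $f:[0,\infty)\to\R^d$ with $f(0)=0$ \emph{admissible} if
\begin{equation}\label{adm}
\sup_{|I|\le1}\frac1{|I|}\int_I\int_I\frac{|f(t)-f(s)|^2}{|t-s|^{1+2H}}\,ds\,dt<\infty ,
\end{equation}
where $I$ runs over intervals in $[0,\infty)$. Let $X=x+B^H+f$, and let $\tau$ be its exit time from $D$. Theorem \ref{main} states that the law of $(\tau,X_\tau)$ is equivalent to $dt\otimes\sigma$, with a density in $L^q$ for some $q>1$. Thus, for Borel sets $E\subset(0,\infty)$ and $F\subset\partial D$,
\[
\PP\{\tau\in E,\ X_\tau\in F\}>0\quad\Longleftrightarrow\quad |E|>0\ \text{ and }\ \sigma(F)>0 .
\]
No smallness is assumed on the Lipschitz constant or on \eqref{adm}. Admissible drifts can lie far outside the Cameron--Martin space, which requires $H+1/2$ derivatives in $L^2$.

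Our second objective is to locate the critical regularity of the drift. Theorem \ref{sharp} shows that the conclusion above holds for every drift with modulus $r^H\ell(r)$ if and only if
\begin{equation}\label{dini}
\int_0^1\ell(r)^2\,\frac{dr}r<\infty .
\end{equation}
So $H$-H\"older continuity is not enough, and for the modulus $r^H\log^{-\alpha}(e/r)$ the exact condition is $\alpha>1/2$.

The paper is organized as follows. Section 2 expresses the hitting measure of a graph through a running maximum. Averaging over the starting point in this way is familiar from the study of persistence \cite{Mol,AGP}. In Section 3 we prove that the hitting measure is doubling, by a bootstrap over scales that replaces the Markov property. We then estimate the distribution of the record points of the path. In Section 4 we compare the hitting measure with its translates. The error is \emph{linear} in the mean square distance of the graph from hyperplanes, and a logarithmic argument in the spirit of Fefferman, Kenig and Pipher \cite{FKP} gives the $A_\infty$ property. Section 5 treats bounded domains and drifts, and Section 6 proves sharpness.

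We close with notation. Put $n=d-1$ and $N=n+1/H$. For $z=(t,x)\in\R\times\R^n$ write $z'=x$ and $\|z\|=\max(|t|^H,|x|)$. This defines the parabolic metric. Its closed balls $\Delta(z,r)$ have Lebesgue measure proportional to $r^N$, and $\av_\Delta$ denotes the average over $\Delta$. Positive constants $c,C$ may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$.

\section{Preliminaries on fractional Brownian motion and graph domains}

\subsection{A decomposition by scales}

Write $B=B^H=(B',B^d)\in\R^n\times\R$, with time set $\R$. Fix $g_0\in C_c^\infty(-1,1)$ with $0\le g_0\le1$ and $g_0=1$ on $[-1/2,1/2]$. Let $\mathcal W$ be an $\R^d$-valued white noise on $\R\times(0,\infty)$. We use the standard representation
\[
B_t-B_s=c_H\int a^{H-1}\Big(g_0\big(\tfrac{t-y}a\big)-g_0\big(\tfrac{s-y}a\big)\Big)\,\mathcal W(dy,da),
\]
which is checked by computing the variance. The \emph{contribution} of a region is this integral restricted to the region.

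For $k\in\mathbb Z$ let $\Pi_k(s)=\{|y-s|\le2^k,\ a\le2^k\}$. The noise in $\Pi_k(s)$ does not affect increments between times outside $(s-2^{k+1},s+2^{k+1})$. Let $Y_k(v)$ be the contribution of $\Pi_k(s)\setminus\Pi_{k-1}(s)$ to $B_{s+v}-B_s$. It is bounded and continuous. It is smooth for $|v|\le2^{k-2}$, since only $a>2^{k-2}$ contributes there. Let $\xi_k(s)$ be the noise of the rectangle $\{|y-s|\le2^{k-3},\ 2^{k-1}<a\le2^k\}$, normalized to be a standard Gaussian vector. Put
\[
\zeta_k(s)=1+|\xi_k(s)|+\sup_{v\ne0}\frac{|Y_k(v)|}{2^{kH}\min(1,2^{-k}|v|)},\qquad
\Theta_j(s)=\sum_{k\in\mathbb Z}2^{-c_0|k-j|}\zeta_k(s),
\]
where $c_0=\min(H,1-H)$. For fixed $s$ the $\zeta_k(s)$ are independent and identically distributed, with Gaussian tails by Fernique's theorem. Note that $|\xi_j|\le\Theta_j$ and $\Theta_{j\pm1}\le2\Theta_j$. Let $j(r)$ be the least integer $j$ with $2^{jH}\ge r$, and write $\Theta(s,r)=\Theta_{j(r)}(s)$. Summing the $Y_k$ gives
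\begin{equation}\label{osc}
|v|^H+|B_{s+v}-B_s|\le Cr\,\Theta(s,r)\qquad\text{for }|v|^H\le r .
\end{equation}
A sum of $m$ consecutive terms $\Theta_j(s)^2$ is at most $\sum_kb_k\zeta_k(s)^2$, with $0\le b_k\le C$ and $\sum b_k\le Cm$. By independence, such a sum satisfies
\begin{equation}\label{expm}
\EE\exp\Big(b\sum_j\Theta_j(s)^2\Big)\le e^{Cbm}\qquad\text{for }0\le b\le c .
\end{equation}

Adding a vector $e$ to $\xi_k(s)$, while keeping the orthogonal part of the noise fixed, adds
\[
2^{kH}\chi\big(2^{-k}(\,\cdot-s)\big)\,e
\]
to the path, up to an additive constant. Here $\chi$ is a fixed function supported in $(-2,2)$, with $0\le\chi\le\chi(0)$ and $\chi=\chi(0)>0$ on $[-1/8,1/8]$. Let $\xi$ be a vector formed from finitely many independent coordinates of this kind. If shifting $\xi$ by $e$ maps an event $A$ into an event $A'$, the Cameron--Martin formula and H\"older's inequality give, for $\lambda>0$ and $0<\eta<1$,
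\begin{equation}\label{shift}
\PP(A,\ |\xi|\le\lambda)\le e^{\lambda|e|+|e|^2/2}\,\PP(A'),\qquad
\PP(A)\le e^{|e|^2/(2\eta)}\,\PP(A')^{1-\eta}.
\end{equation}

\subsection{The hitting measure of a graph}

Let $\varphi:\R\times\R^n\to\R$ be $L$-Lipschitz for the parabolic metric. Under the $\sigma$-finite measure $\QQ=dx\otimes\PP$, where $x\in\R^n$, set
\[
Z_t=(t,x+B_t'),\qquad V_t=B_t^d-\varphi(Z_t),\qquad M_t=\max_{[0,t]}V,\qquad G_t=M_t-V_t .
\]
We write $\QQ[\,\cdot\,]$ for integration. A \emph{record time} is a time $t\ge0$ with $G_t=0$, and $T(t)$ is the last record time in $[0,t]$. The \emph{hitting measure} $\omega=\omega_\varphi$ is defined by
\[
\omega(\psi)=\QQ\Big[\int_0^\infty\psi(Z_t)\,dM_t\Big].
\]
For $y<\varphi(0,x)$, the path $(x,y)+B$ first meets the moving graph at the time $\tau$ when $M$ reaches $-y$. Hence
\begin{equation}\label{hit}
\omega(A)=\iint_{y<\varphi(0,x)}\PP\{\tau<\infty,\ (\tau,x+B'_\tau)\in A\}\,dx\,dy .
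\end{equation}

For $z=(t,x)$ with $t\ge0$, let $\PP_z$ be the probability under which $Z_s=(s,x+B_s'-B_t')$. Then $\QQ=\int\PP_{(t,x)}\,dx$ for every $t$. Define
\[
p(z,r)=\PP_z(G_t\le r).
\]
Under $\PP_z$, the variable $G_t$ is a $(1+L)$-Lipschitz function of $B-B_t$ in the uniform norm.

By \eqref{osc}, the oscillations of $Z$, $V$, $M$ and $G$ on $\{t:|t-s|^H\le r\}$ are at most $Cr\Theta(s,r)$. We use this without further comment. Let $\cE(z,r)$ be the event that $Z$ meets $\Delta(z,r)$ and that some record time $s$ satisfies $|s-t|^H\le r$. Then
\begin{equation}\label{onE}
G_t+\|Z_t-z\|\le Cr\,\Theta(t,r)\qquad\text{on }\cE(z,r).
\end{equation}
The scaling $\varphi\mapsto r^{-1}\varphi(r^{1/H}t,rx)$ preserves $L$, so we may always normalize one radius to $1$.

\subsection{Flatness coefficients}

Define
\[
\beta(z,r)^2=r^{-2}\min_A\ \av_{\Delta(z,r)}|\varphi-A|^2 ,
\]
where $A$ runs over the affine functions of the space variable alone. Let $A_{z,r}$ be the minimizer and $a_{z,r}$ its gradient. Both $\beta$ and $|a_{z,r}|$ are at most $CL$. If $\Delta(w,\varrho)\subset\Delta(z,r)$ and $r\le8\varrho$, the equivalence of norms on affine functions gives
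\begin{equation}\label{b1}
\beta(w,\varrho)+|a_{w,\varrho}-a_{z,r}|\le C\beta(z,r).
\end{equation}
Since $\varphi-A_{z,r}$ is Lipschitz, we also have
\begin{equation}\label{b2}
\sup_{\Delta(z,r)}|\varphi-A_{z,r}|\le Cr\,\beta(z,r)^{2/(N+2)} .
\end{equation}
We call $\varphi$ \emph{regular} if, for some $L_1$ and all $z$ and $R$,
\begin{equation}\label{carl}
\int_0^R\int_{\Delta(z,R)}\beta(w,r)^2\,dw\,\frac{dr}r\le L_1R^N .
\end{equation}
For $H=1/2$ this is a form of the Lewis--Murray condition; see \cite{BHMN}. Dorronsoro's theorem \cite{Dor} says that every Lipschitz function on $\R^n$ satisfies the Euclidean analogue of \eqref{carl}, with Euclidean balls and with $n$ in place of $N$.

\section{Hitting estimates for Lipschitz graphs}

In this section $\varphi$ is only assumed to be $L$-Lipschitz. Constants depend on $H,d,L$, and on a small parameter $\eta$ when one is present. A constant in a power, as in $\lambda^C$ or $\Lambda^{C\eta}$, depends only on $H,d,L$.

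\subsection{The doubling property}

\begin{proposition}\label{doub}
There is a constant $K$ with the following properties. Let $z=(t,x)$ and $w$ have nonnegative time coordinates. Let $\mu\ge1$, $\lambda\ge0$, $0<\varrho\le r$ and $s\in\R$. Then
\begin{align}
p(w,\mu r)&\le C\mu^Kp(z,r)\qquad\text{if }\|w-z\|\le\mu r,\label{d1}\\
\PP_z\big(G_t\le\mu r,\ \Theta(s,\varrho)\ge\lambda\big)&\le C\mu^Ke^{-c\lambda^2}p(z,r),\label{d2}\\
\QQ\big(\cE(z,r),\ \Theta(s,\varrho)\ge\lambda\big)&\le Ce^{-c\lambda^2}r^np(z,r),\label{d3}\\
\omega(\Delta(z,r))&\asymp r^dp(z,r)>0.\label{d4}
\end{align}
In particular, $\omega$ is doubling.
\end{proposition}

We first show that polynomial growth of $p$ controls the effect of conditioning on the noise.

\begin{lemma}\label{dec}
Fix $z$ and $r$, and suppose that $p(z,\mu r)\le A\mu^Kp(z,r)$ for all $\mu\ge1$. If an event $\mathcal A$ depends only on the noise in $\Pi_k(s)$, then for $0<\eta<1$ and $\mu\ge1$,
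\[
\PP_z(G_t\le\mu r,\ \mathcal A)\le C(\mu+2^{kH}/r)^K\,p(z,r)\,\PP(\mathcal A)^{1-\eta}.
\]
Moreover, \eqref{d2} holds for this $z$ and $r$. Here the constants may also depend on $A$ and $K$.
\end{lemma}

\begin{proof}
Let $G^\circ$ be $G_t$ computed after removing the contribution of $\Pi_k(s)$. Then $|G_t-G^\circ|\le2^{kH}U$, where $U=C\sum_{i\le k}2^{(i-k)H}\zeta_i(s)\ge1$ has Gaussian tails. The variable $G^\circ$ is independent of $(U,1_{\mathcal A})$. Using a median of $U$, we get $\PP_z(G^\circ\le v)\le2p(z,v+C2^{kH})$ for all $v$. Therefore
\[
\PP_z(G_t\le\mu r,\ \mathcal A)\le2\,\EE\big[1_{\mathcal A}\,p(z,\mu r+C2^{kH}U)\big],
\]
and H\"older's inequality gives the first claim.

If $\Theta_j(s)\ge\lambda\ge1$, with $j=j(\varrho)$, then $\zeta_k(s)\ge c\lambda2^{c_0|k-j|/2}$ for some $k$. The first claim with $\eta=1/2$ bounds the left side of \eqref{d2} by
\[
C\mu^Kp(z,r)\sum_k2^{K|k-j|}\exp\big(-c\lambda^22^{c_0|k-j|}\big).
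\]
This proves \eqref{d2} for $\lambda\ge1$. For $\lambda<1$ it is the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{doub}]
We begin with \eqref{d1} for $w=z$. Let $K>0$ be arbitrary for the moment. In this part of the proof, only constants with a subscript $K$ depend on it. Choose $R\ge r$ maximizing $p(z,R)/R^K$, and rescale so that $R=1$. Lemma \ref{dec} applies at radius $1$ with $A=1$.

Fix $m\ge1$ and consider $\Theta_j=\Theta_j(t)$ for $-m\le j\le0$. We have $\Theta_j\le\widetilde\Theta_j+2^{-c_0|j|}\Theta_0$, where $\widetilde\Theta_j$ contains only the terms with $k\le0$. By \eqref{expm}, $\PP(\sum_j\widetilde\Theta_j^2>Cm+v)\le e^{-cv}$. Apply the first part of Lemma \ref{dec} to this event, and the second part to $\Theta_0$. We obtain
\[
\PP_z\Big(G_t\le1,\ \sum_j\Theta_j^2\le S\Big)\ge\tfrac12\,p(z,1),\qquad S=Cm+C_K .
\]
At most $e^{4S}$ vectors $(n_j)$ of positive integers satisfy $\sum n_j^2\le4S$. So for one of them, the event
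\[
\{G_t\le1,\ \lceil\Theta_j\rceil=n_j\text{ for }-m\le j\le0\}
\]
has probability at least $\frac12e^{-4S}p(z,1)$.

Now increase $\xi^d_{j-2}(t)$ by $C_1n_j$ for each $j$. This raises none of the differences $V_{t-v}-V_t$. It lowers those with $v\ge2^{j-1}$ by at least $cC_1n_j2^{jH}$. Before the shift, these differences were at most $Cn_j2^{jH}$ for $0\le v\le2^j$, and at most $1$ for all $v\in[0,t]$. If $C_1$ is large, then after the shift
\[
G_t\le Cn_{-m}2^{-mH}\le C_K2^{-mH/2}.
\]
The shift and the vector $(\xi^d_{j-2}(t))_j$ both have norm at most $C\sqrt S$. By \eqref{shift},
\[
p(z,C_K2^{-mH/2})\ge e^{-CS}p(z,1)\ge c_Ke^{-Cm}p(z,1).
\]
Hence $p(z,\eps)\ge c_K\eps^{K_0}p(z,1)$ for $0<\eps\le1$, where $K_0$ does not depend on $K$. Take $K=K_0$. In the original scale, this gives
\[
\frac{p(z,r)}{r^K}\ge c\,\frac{p(z,R)}{R^K}\ge c\,\frac{p(z,\mu r)}{(\mu r)^K}.
\]
Thus $p>0$ and \eqref{d1} holds for $w=z$. Lemma \ref{dec} now gives \eqref{d2}.

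Let $w=(s,y)$ with $\|w-z\|\le r$, and realize $\PP_z$ and $\PP_w$ with the same noise. The two versions of $Z$ differ by a constant vector of length at most $Cr\Theta(t,r)$. So $G_t$ under $\PP_z$ and $G_s$ under $\PP_w$ differ by at most $Cr\Theta(t,r)$. By \eqref{d2}, $p(z,r)\le2p(w,Cr)\le Cp(w,r)$. By symmetry $p(z,r)\asymp p(w,r)$, and \eqref{d1} follows in general.

For \eqref{d3}, split according to $2^i\le\Theta(t,r)<2^{i+1}$, $i\ge0$, and use $\QQ=\int\PP_{(t,y)}\,dy$. By \eqref{onE}, \eqref{d1} and \eqref{d2}, the $i$th part is at most $C2^{Ci}e^{-c\max(4^i,\lambda^2)}r^np(z,r)$. Summing proves \eqref{d3}. The upper bound in \eqref{d4} follows, since $\omega(\Delta(z,r))\le Cr\,\QQ[\Theta(t,r);\cE(z,r)]$.

For the lower bound, let $\varrho=\eps r$, $j=j(\varrho)$, $s=t+2^j$ and $|y-x|\le\varrho$. For a large constant $\lambda$, the event $\{G_t\le\varrho,\ \Theta(t,\varrho)\le\lambda,\ \Theta(s,\varrho)\le\lambda\}$ has $\PP_{(t,y)}$-probability at least $c\,p(z,\varrho)$. On this event $Z([t,s])\subset\Delta(z,r)$, provided the constant $\eps$ is small. Increasing $\xi^d_{j-1}(s)$ by a large constant leaves $Z$ unchanged and gives $M_s-M_t\ge\varrho$. Apply \eqref{shift} and integrate over $y$.
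\end{proof}

For $\varphi=0$ we have $\omega=c\,t^{H-1}dt\,dx$. So \eqref{d4} recovers the persistence bound
\begin{equation}\label{pers}
\PP\Big(\max_{0\le v\le1}B^d_{-v}\le\eps\Big)\le C\eps^{1/H-1},\qquad\eps>0 .
\end{equation}
The exponent is due to Molchan \cite{Mol}. See \cite{AGP,Mon,Sharp} for sharper forms of his result.

\subsection{Distant records}

For the rest of this section fix $z_0=(t_0,x_0)$ with $t_0\ge2$, and write
\[
J=[t_0-1,t_0+1],\qquad \cE=\cE(z_0,1),\qquad p_0=p(z_0,1),\qquad\langle w\rangle=1+\|w-z_0\| .
\]
Since $\cE\subset\cE(z_0,R)$ for $R\ge1$, Proposition \ref{doub} gives
\begin{equation}\label{tail}
\QQ\big(\cE,\ \Theta(s,\varrho)\ge\lambda\big)\le CR^Ce^{-c\lambda^2}p_0\qquad(\varrho\le R,\ R\ge1).
\end{equation}
Put $w_*=Z_{T(t_0-1)}$ and $\mathsf D=\sup_{t\in J}\langle Z_{T(t)}\rangle$.

\begin{lemma}\label{far}
\emph{i)} For $R\ge1$, $\QQ(\cE,\ \mathsf D>R)\le CR^{-1/8}p_0$.

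\emph{ii)} Let $0\le h_0\le1$, and define $\widetilde\omega$ like $\omega$, with $\max_{[-h_0,t]}V$ in place of $M_t$. The total variation of $\omega-\widetilde\omega$ on $\Delta(z_0,1)$ is at most $Ct_0^{-H/8}p_0$.
\end{lemma}

\begin{proof}
We first show that, for $z=(t,x)$ and $r,R>0$,
\begin{equation}\label{tie}
\PP_z\big(G_t\le r,\ V_s\ge V_t-r\text{ for some }s\in[0,t-R^{1/H}]\big)\le C(r/R)^{1/2}p(z,r).
\end{equation}
We may assume $R\ge r$. Put $\xi=\xi^d_{j(R)-2}(t)$ and $\lambda=(R/r)^{1/2}$. By \eqref{d1} and \eqref{d2}, the part where $\xi>\lambda$ has probability at most $C(R/r)^Ke^{-c\lambda^2}p(z,r)$.

For the other part, condition on the noise orthogonal to $\xi$. The variable $M_{t-R^{1/H}}-V_t$ is affine in $\xi$, with slope of order $-R$, and it lies in $[-r,r]$ on our event. This confines $\xi$ to an interval of length $Cr/R$. If a value $v\le\lambda$ of $\xi$ realizes the event, then $G_t\le r$ for all $\xi\ge v$. The Gaussian density at $v$ is at most $C\lambda\PP(\xi\ge v)$. So the conditional probability of this part is at most $C\lambda r/R$ times that of $\{G_t\le r\}$. This proves \eqref{tie}.

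Now let $R\ge1$ and $\lambda=\log(eR)$. Integrate \eqref{tie} over the position of $Z_{t_0}$, using \eqref{onE} on $\{\Theta(t_0,1)\le\lambda\}$ and \eqref{tail} on its complement. For any fixed $C_1$, we get
\begin{equation}\label{tie2}
\QQ\big(\cE,\ V_s\ge V_{t_0}-C_1\log(eR)\text{ for some }s\in[0,t_0-R^{1/H}]\big)\le CR^{-1/4}p_0 .
\end{equation}

i) We have $V_{T(t_0-1)}\ge V_{t_0-1}\ge V_{t_0}-C\Theta(t_0,1)$. By \eqref{tie2} and \eqref{tail}, the part of $\cE$ where $(t_0-T(t_0-1))^H\ge R^{1/2}$ has measure at most $CR^{-1/8}p_0$. On the rest of $\cE$, $\mathsf D\le C\Theta(t_0,1)+CR^{1/2}\Theta(t_0,R^{1/2})$, and \eqref{tail} applies.

ii) Let $m=\max_{[-h_0,0]}V$. The new running maximum is $\max(m,M_t)$, and its increments are at most those of $M$. It differs from $M$ on $J$ only if $m>V_{t_0-1}$. This forces $V_0\ge V_{t_0}-C\Theta(0,1)-C\Theta(t_0,1)$. By \eqref{tail} and \eqref{tie2} with $R=t_0^H$, this part of $\cE$ has measure at most $Ct_0^{-H/4}p_0$. The increment of $M$ over $J$ is at most $C\Theta(t_0,1)$, so the Cauchy--Schwarz inequality finishes the proof.
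\end{proof}

\subsection{Records near flat points}

Let $\mathcal D_j$, $j\ge0$, be the partition of $J$ into $2^j$ equal intervals, and put $r_j=2^{-jH}$. Define
\[
\cR_j=\{Z_{T(t)}:\ t\text{ is an endpoint in }\mathcal D_j\},\qquad
\nu_j(A)=p_0^{-1}\,\QQ[\#(\cR_j\cap A);\ \cE].
\]
For $\varrho\le R$, say that $\varphi$ is \emph{$\delta$-flat at $(w,\varrho,R)$} if there is $a\in\R^n$ such that
\[
|\varphi(w+v)-\varphi(w)-a\cdot v'|\le\delta\max(\|v\|,\varrho)\qquad\text{for }\|v\|\le R .
\]

\begin{proposition}\label{frost}
For every $\eta>0$, the total mass of $\nu_j$ is at most $Cr_j^{-1-\eta}$. Moreover, there is $\delta>0$ with the following property. Let $w=(s,y)$ with $s>0$, $R/2\le\langle w\rangle\le R$ and $\varrho\le R\le s^H$. If $\varphi$ is $\delta$-flat at $(w,\varrho,R)$, then
\begin{equation}\label{fr}
\nu_j(\Delta(w,\varrho))\le Cr_j^{-1-\eta}\Lambda^\eta\,(\varrho/R)^N\max(1,1/\varrho),\qquad\Lambda=R/\min(1,\varrho).
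\end{equation}
\end{proposition}

Two lemmas are needed. The first says that the exponent in \eqref{pers} is stable.

\begin{lemma}\label{cone}
For every $\eta>0$ there is $\delta>0$ such that, for all unit vectors $e$ and all $\eps\in(0,3]$,
\[
\PP\big(e\cdot B_{-v}\le\eps+7\delta(v^H+|B_{-v}|)\text{ for }0\le v\le1\big)\le C\eps^{1/H-1-\eta}.
\]
\end{lemma}

\begin{proof}
By isotropy, let $e$ be the last basis vector. Condition on the first $n$ coordinates of the noise, and let $\Theta_j'\le\Theta_j(0)$ be built from these coordinates alone. If $7\delta\le1/2$, the event implies $B^d_{-v}\le2\eps+C\delta2^{jH}\Theta'_j$ for $0\le v\le2^j\le1$. Choose $m\ge1$ with $2^{-mH}\asymp\eps$. Increasing $\xi^d_{j-2}(0)$ by $C\delta\Theta_j'$, for $-m\le j\le0$, maps the event into $\{\max_{v\le1}B^d_{-v}\le C\eps\Theta'_{-m}\}$. By \eqref{shift} and \eqref{pers}, for $0<\eta_1<1$ its probability is at most
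\[
C\,\EE\Big[(\eps\Theta'_{-m})^{(1/H-1)(1-\eta_1)}\exp\Big(C\delta^2\eta_1^{-1}\sum_j(\Theta'_j)^2\Big)\Big].
\]
By Cauchy--Schwarz and \eqref{expm}, this is at most $C\eps^{(1/H-1)(1-\eta_1)}e^{C\delta^2m/\eta_1}$ when $\delta^2/\eta_1$ is small. Choose $\eta_1$ small, and then $\delta$.
\end{proof}

The second lemma expresses the cost of a record in terms of nearby noise only. Put $b=6+2H/(1-H)$.

\begin{lemma}\label{loc}
Let $\eta$ be small, let $\delta$ be given by Lemma \ref{cone}, and let $\lambda$ exceed a large constant. Suppose that $\varphi$ is $\delta$-flat at $(w,\varrho,R)$, where $w=(s,y)$ and $R\le s^H$. Put $k=j(R\lambda^{-6})$. There is an event $\mathcal A$, depending only on the noise in $\Pi_{k-1}(s)$, such that
\[
\PP(\mathcal A)\le C\lambda^C(\varrho/R)^{1/H-1-\eta},
\]
and such that $\mathcal A$ occurs, for any starting point of $Z$, whenever
\[
G_s\le\lambda^2\varrho,\qquad\|Z_s-w\|\le\lambda^2\varrho,\qquad\Theta_k(s)\le\lambda,\qquad\Theta(s,R\lambda^{-b})\le\lambda .
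\]
\end{lemma}

\begin{proof}
Let $R_1=R\lambda^{-b}$. If $\lambda^2\varrho\ge R_1$, take the sure event. Otherwise put $W_v=B_{s-v}-B_s$ for $0\le v\le R_1^{1/H}$. Under the stated conditions, $Z_{s-v}\in\Delta(w,R)$ and $V_{s-v}-V_s\le\lambda^2\varrho$. With $e=(-a,1)/\sqrt{1+|a|^2}$, flatness gives
\[
e\cdot W_v\le3\lambda^2\varrho+\delta(v^H+|W_v|).
\]
Let $\widetilde W$ be the contribution of $\Pi_{k-1}(s)$ to $W$, and let $U=\sum_{i\ge k}2^{-c_0(i-k)}\zeta_i(s)\le\Theta_k(s)$. If $U\le\lambda$, the choice of $b$ gives
\[
|W_v-\widetilde W_v|\le2^{k(H-1)}vU\le C\lambda^{-1}v^H\le\delta v^H .
\]
So we may take
\[
\mathcal A=\{e\cdot\widetilde W_v\le3\lambda^2\varrho+3\delta(v^H+|\widetilde W_v|)\text{ for }0\le v\le R_1^{1/H}\}.
\]
The event $\{U\le\lambda\}$ is independent of $\mathcal A$ and has probability at least $1/2$. On their intersection, $W$ satisfies the inequalities defining $\mathcal A$ with $7\delta$ in place of $3\delta$. Scaling and Lemma \ref{cone} give the bound on $\PP(\mathcal A)$.
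\end{proof}

\begin{proof}[Proof of Proposition \ref{frost}]
It suffices to prove the estimates with $C\eta$ in place of $\eta$. Put $\lambda=\lambda_0\Lambda^\eta$, where $\lambda_0$ is a large constant. Errors of the form $C\Lambda^Ce^{-c\lambda^2}p_0$ are at most $C\Lambda^{-N}p_0$, and we call them negligible. Lemma \ref{loc}, Lemma \ref{dec} and \eqref{d2} give, under the flatness hypothesis,
\begin{equation}\label{one}
p(w,\varrho)\le C\big(\PP(\mathcal A)^{1-\eta}+e^{-c\lambda^2}\big)p(w,R)\le C\Lambda^{C\eta}(\varrho/R)^{1/H-1}R^Kp_0 .
\end{equation}

\emph{Step 1: the points other than $w_*$.} Let $\nu_j^\circ$ be their contribution to $\nu_j$. These points are records with times in $J$, and each interval of $\mathcal D_j$ supplies at most one. Consider any ball $\Delta(w,\varrho)$ centered at a nonnegative time, and put $r=\min(r_j,\varrho)$. Cover its intersection with $J\times\R^n$ by balls $\Delta(z_i,r)$ with bounded overlap, centered in that intersection. Each contains at most $C$ points of $\cR_j$. By \eqref{d3} and \eqref{d4}, it contains one on an event of measure at most $C\omega(\Delta(z_i,r))/r$. Summing gives
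\begin{equation}\label{count}
p_0\,\nu_j^\circ(\Delta(w,\varrho))\le Cr^{-1}\omega(\Delta(w,2\varrho))\le Cr_j^{-1}\max(1,1/\varrho)\,\varrho^dp(w,\varrho).
\end{equation}
On $\cE$, these points lie within $C\Theta(t_0,1)$ of $z_0$. Hence also
\begin{equation}\label{gauss}
\nu_j^\circ\{\langle\cdot\rangle\ge R/4\}\le C2^je^{-cR^2}.
\end{equation}
By \eqref{count}, $\nu_j^\circ(\Delta(z_0,R))\le Cr_j^{-1}R^C$ for $R\ge1$. Combine this with \eqref{gauss} on dyadic annuli, using $\min(X,Y)\le X^{1-\eta}Y^\eta$. Since $w_*$ contributes at most $\QQ(\cE)/p_0\le C$, we obtain the bound on the total mass.

This also proves \eqref{fr} when $\varrho\ge R/4$. For $\varrho<R/4$, insert \eqref{one} in \eqref{count} and interpolate with \eqref{gauss} in the same way. The Gaussian factor absorbs the powers of $R$, and \eqref{fr} follows for $\nu_j^\circ$.

\emph{Step 2: the point $w_*$.} It remains to prove
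\begin{equation}\label{two}
\QQ(\cE,\ w_*\in\Delta(w,\varrho))\le C\Lambda^{C\eta}(\varrho/R)^N\max(1,1/\varrho)\,p_0 .
\end{equation}
If $\varrho\ge R\lambda^{-8}$, this follows from $\QQ(\cE)\le Cp_0$. If $R\le\lambda^8$, it follows from $\QQ(\cE(w,\varrho))\le C\varrho^np(w,\varrho)$ and \eqref{one}. So assume $\max(1,\varrho)<R\lambda^{-8}$.

By \eqref{tail}, up to a negligible error we may suppose that $\Theta(t_0,1)$, $\Theta(t_0,R\lambda^{-2})$, $\Theta(s,\varrho)$ and the two variables $\Theta$ in Lemma \ref{loc} are at most $\lambda$. The event in \eqref{two} then implies
\begin{equation}\label{cons}
G_{t_0}+\|Z_{t_0}-z_0\|\le C_1\lambda,\quad G_s+\|Z_s-w\|\le C_1\lambda\varrho,\quad|V_s-V_{t_0}|\le C_1\lambda\max(1,\varrho).
\end{equation}
For the last inequality we used $V_{t_0-1}\le V_{T(t_0-1)}\le V_{t_0}+G_{t_0}$. In particular, the event $\mathcal A$ of Lemma \ref{loc} occurs. We may also assume $|t_0-s|^H>R\lambda^{-2}$, since otherwise \eqref{cons} gives the contradiction $\langle w\rangle\le CR/\lambda$. Since $s\le t_0+\varrho^{1/H}$, we then have $s<t_0$.

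Fix $z=(t_0,x)$ with $|x-x_0|\le C_1\lambda$. Under $\PP_z$, \eqref{cons} confines $B_s-B_{t_0}$ to a deterministic box $\mathcal B$ of volume at most $C\lambda^d\varrho^n\max(1,\varrho)$. It also implies the event
\[
\mathcal A'=\{V_t-V_{t_0}\le C_1\lambda\text{ for all }t\in[0,t_0]\text{ with }|t-s|\ge2^{k+1}\},
\]
which depends only on the noise outside $\Pi_k(s)$. Thus $\mathcal A$ and $\mathcal A'$ are independent, and both are determined by the noise orthogonal to $\xi_k(s)$. The coefficient of $\xi_k(s)$ in $B_s-B_{t_0}$ is $2^{kH}\chi(0)\asymp R\lambda^{-6}$. Integrating first over $\xi_k(s)$, we get
\[
\PP_z(\mathcal A,\ \mathcal A',\ B_s-B_{t_0}\in\mathcal B)\le C\lambda^C\,\frac{\varrho^n\max(1,\varrho)}{R^d}\,(\varrho/R)^{1/H-1-\eta}\,\PP_z(\mathcal A').
\]
After integration over $x$, this proves \eqref{two}, provided $\PP_z(\mathcal A')\le C\lambda^Cp_0$.

To prove the last bound, note that on $\mathcal A'$,
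\[
V_t-V_{t_0}\le C_1\lambda+C2^{kH}\Theta_k(s)\qquad\text{for }|t-s|\le2^{k+1}.
\]
In particular $G_{t_0}\le CR\,\Theta_k(s)$. Let $l=j(R\lambda^{-3})$. By \eqref{d2} at radius $R$, summed over dyadic values of $\max(\Theta_k(s),\Theta_l(s))$, the part of $\mathcal A'$ where this maximum exceeds $\lambda$ is negligible. On the remaining part, decrease $\xi_l^d(s)$ by $C\lambda^{-2}$. The corresponding bump vanishes at $t_0$, and has constant height of order $CR\lambda^{-5}$ on $|t-s|\le2^{k+1}$. For large $C$ the shifted path therefore satisfies $G_{t_0}\le C_1\lambda$. By \eqref{shift}, this part has probability at most $Cp(z,C_1\lambda)\le C\lambda^Cp_0$.
\end{proof}

\section{Absolute continuity of the hitting measure of a graph}

The main result of this section extends the theorem of Lewis and Murray to every Hurst index.

\begin{theorem}\label{ainf}
Let $H\in(0,1)$ and $d\ge1$, and let $\varphi$ be $L$-Lipschitz and regular. Then $\omega_\varphi$ is equivalent to Lebesgue measure on $(0,\infty)\times\R^n$. There are $C,\theta>0$, depending only on $H,d,L,L_1$, such that
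\[
\frac{\omega_\varphi(A)}{\omega_\varphi(\Delta)}\le C\Big(\frac{|A|}{|\Delta|}\Big)^\theta
\]
for every ball $\Delta=\Delta((t,x),r)$ with $t\ge(2r)^{1/H}$ and every Borel set $A\subset\Delta$.
\end{theorem}

The proof rests on a comparison of $\omega$ with its translates. Fix $\kappa=H/100$ and $\eta=\kappa/4$, and for $z=(t,x)$ with $t>0$ define
\[
\gamma(z,r)^2=\Big(\frac r{t^H}\Big)^{\kappa}+\sum_{l\ge0}\sum_{i\in\mathbb Z}2^{-\kappa(l+|i|)/4}\av_{\Delta(z,2^lr)}\beta(\cdot,2^ir)^2 .
\]

\begin{proposition}\label{harn}
Let $\varphi$ be $L$-Lipschitz, let $z=(t,x)$ with $t^H\ge4r$, and let $\|h\|\le r$. If $\psi$ is $r^{-1}$-Lipschitz for the parabolic metric and supported in $\Delta(z,r)$, then
\[
|\omega(\psi(\cdot-h))-\omega(\psi)|\le C\gamma(z,r)\,\omega(\Delta(z,r)).
\]
\end{proposition}

We normalize $r=1$, write $z=z_0$, and use the notation of Section 3. Put
\[
u=\varphi(\cdot+h)-\varphi,\qquad\varphi_\vartheta=\varphi+\vartheta u\quad(0\le\vartheta\le1).
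\]
Every $\varphi_\vartheta$ is $L$-Lipschitz. Since $|u|\le L$, the values of $p_0$ for these functions are comparable, by \eqref{d1}. The coefficients $\beta$ control $u$ only in mean square. The next lemma turns this into control along the record points.

\begin{lemma}\label{trace}
There is a Borel function $g\ge0$ such that, for all $v$ and $w$,
\begin{equation}\label{haj}
|u(v)-u(w)|\le C\min(1,\|v-w\|)^{1/4}\big(g(v)+g(w)\big),
\end{equation}
and such that the measures $\nu_j$ associated with any $\varphi_\vartheta$ satisfy
\begin{equation}\label{g2}
\int g(w)^2\langle w\rangle^{-\kappa}\,\nu_j(dw)\le Cr_j^{-1-\eta}\gamma(z_0,1)^2 .
\end{equation}
\end{lemma}

\begin{proof}
All radii in this proof are powers of $2$. For $R\ge2$ let $\Gamma_R=\{R/2\le\langle w\rangle<R\}$. For $w\in\Gamma_R$ and $\varrho\le R$, put
\[
S(w,\varrho)=\sum_{\varrho\le2^i\le R}\big(\beta(w,2^i)+\beta(w+h,2^i)\big)+\sum_{1\le2^i\le4R}\beta(z_0,2^i).
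\]
Define
\[
\bar S=\min(1,S),\qquad g(w)=\sum_{\varrho\le1}\varrho^{3/4}\bar S(w,\varrho).
\]
Chaining \eqref{b1} through $\Delta(z_0,4R)$ shows that $a_{w,\varrho}$ and $a_{w+h,\varrho}$ are both within $CS(w,\varrho)$ of $a_0=a_{z_0,1}$. So the mean oscillation of $u$ on $\Delta(w,\varrho)$ is at most $C\varrho\bar S(w,\varrho)$; the truncation is allowed because $u$ is Lipschitz. Comparing $\varphi$ with $A_{w,2}$ on $\Delta(w,2)$ also gives
\[
|\av_{\Delta(w,1)}u-a_0\cdot h'|\le C\bar S(w,1).
\]
Telescoping the averages, we get $|u(w)-\av_{\Delta(w,\varrho)}u|\le C\varrho^{1/4}g(w)$ for $\varrho\le1$, and $|u(w)-a_0\cdot h'|\le Cg(w)$. The second bound proves \eqref{haj} when $\|v-w\|>1/4$. Otherwise choose $\varrho$ with $\|v-w\|\le\varrho<2\|v-w\|$, and use the first bound together with $\Delta(v,\varrho)\subset\Delta(w,2\varrho)$.

We turn to \eqref{g2}. As $g$ is bounded, the annuli with $R>t_0^H/2$ contribute at most $Cr_j^{-1-\eta}t_0^{-H\kappa}$ in total. Fix $R\le t_0^H/2$ and $\varrho\le1$. Every $(s,y)\in\Gamma_R$ has $s^H\ge R$. Take $\delta$ from Proposition \ref{frost}. By \eqref{b2} and the comparison of gradients above, there is a constant $\delta_1>0$ such that $S(w,r)\le\delta_1$ makes $\varphi$ and $\varphi(\cdot+h)$ both $\delta$-flat at $(w,r,R)$. The same then holds for $\varphi_\vartheta$.

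For $w\in\Gamma_R$, let $r(w)$ be the largest $r\in[\varrho,R]$ with $S(w,r)>\delta_1$, and let $r(w)=\varrho$ if there is none. Then $\bar S(w,\varrho)\le CS(w,r(w))$. Either $r(w)=R$, or $\varphi_\vartheta$ is $\delta$-flat at $(w,2r(w),R)$. In both cases Proposition \ref{frost} gives
\begin{equation}\label{stop}
\nu_j(\Delta(w,2r(w)))\le\mathsf K\,(r(w)/R)^N,\qquad\mathsf K=Cr_j^{-1-\eta}(R/\varrho)^\eta\varrho^{-1}.
\end{equation}
With this fixed $R$, let $S^*(v)$ be the expression defining $S(v,\varrho)$, with the first sum extended up to $2R$. By \eqref{b1}, $S(w,r(w))\le CS^*(v)$ for $v\in\Delta(w,r(w))$. For each level set $E_r=\{w\in\Gamma_R:r(w)=r\}$, Fubini's theorem and \eqref{stop} give
\[
\int_{E_r}\bar S(\cdot,\varrho)^2d\nu_j\le Cr^{-N}\int S^*(v)^2\,\nu_j(E_r\cap\Delta(v,r))\,dv\le C\mathsf K\av_{\Delta(z_0,2R)}(S^*)^2 .
\]
There are at most $C\log(R/\varrho)$ level sets, and at most $C\log(R/\varrho)$ terms in $S^*$. Moreover $g^2\le C\sum_{\varrho\le1}\varrho^{5/4}\bar S(\cdot,\varrho)^2$. So the annuli under consideration contribute at most
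\[
Cr_j^{-1-\eta}\sum_{R\ge2}\sum_{\varrho\le1}\Big(\frac\varrho R\Big)^{\kappa/2}\Big(\sum_{\varrho\le2^i\le2R}\av_{\Delta(z_0,4R)}\beta(\cdot,2^i)^2+\sum_{1\le2^i\le4R}\beta(z_0,2^i)^2\Big).
\]
By \eqref{b1}, $\beta(z_0,2^i)^2\le C\av_{\Delta(z_0,2^i)}\beta(\cdot,2^{i+1})^2$. Summing the geometric series gives \eqref{g2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{harn}]
We may assume that the time coordinate $h_0$ of $h$ is nonnegative. Otherwise exchange $z_0$ and $z_0+h$; this keeps $t_0\ge2$ and changes the right side by a bounded factor. By stationarity of increments, $\omega_\varphi(\psi(\cdot-h))=\widetilde\omega_{\varphi_1}(\psi)$, with $\widetilde\omega$ as in Lemma \ref{far}. By part ii) of that lemma, it suffices to bound $\omega_{\varphi_1}(\psi)-\omega_{\varphi_0}(\psi)$.

We expand the integral dyadically, as in Young integration. For $I\in\mathcal D_j$ let $t_I$ be its left endpoint and $\hat I$ its parent. Put $c_I=\psi(Z_{t_I})-\psi(Z_{t_{\hat I}})$ for $j\ge1$, and $c_J=\psi(Z_{t_J})$. Let $M^\vartheta$ and $T^\vartheta$ correspond to $\varphi_\vartheta$. Then
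\[
\int\psi(Z_t)\,dM^\vartheta_t=\sum_{j\ge0}\ \sum_{I=[s,t]\in\mathcal D_j}c_I\,(M^\vartheta_t-M^\vartheta_s).
\]
The coefficients $c_I$ do not depend on $\vartheta$. The map $\vartheta\mapsto M_t^\vartheta$ is a maximum of affine functions with bounded slopes, so
\begin{equation}\label{env}
M^1_t-M^0_t=-\int_0^1u(Z_{T^\vartheta(t)})\,d\vartheta .
\end{equation}
Consequently $|\omega_{\varphi_1}(\psi)-\omega_{\varphi_0}(\psi)|\le\int_0^1\sum_je_j(\vartheta)\,d\vartheta$, where
\[
e_j(\vartheta)=\QQ\Big[\max_{I\in\mathcal D_j}|c_I|\ \sum_{i\ge1}|u(w_i)-u(w_{i-1})|\ ;\ \cE\Big].
\]
Here $w_0=w_*,w_1,\dots$ are the points of $\cR_j$ in chronological order, and all objects refer to $\varphi_\vartheta$. We may restrict to $\cE$, because a nonzero term requires both a visit to $\Delta(z_0,1)$ and a record time in $J$.

Let $\mathcal H=\sup_jr_j^\eta\max_{I\in\mathcal D_j}\Theta(t_I,r_j)$. By \eqref{d3} and a union bound, $\QQ[\mathcal H^m;\cE]\le C_mp_0$ for every $m$. We have $\|Z_t-Z_s\|\le C\mathcal H|t-s|^{H(1-\eta)}$ on $J$, and $|c_I|\le C\mathcal Hr_j^{1-\eta}$. The times of $w_1,w_2,\dots$ lie in $J$, so the concavity of $t\mapsto t^{H/4}$ gives
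\[
\sum_{i\ge1}\min(1,\|w_i-w_{i-1}\|)^{1/2}\le C\mathcal H\,(\#\cR_j)^{1-H/4}.
\]
By \eqref{haj} and the Cauchy--Schwarz inequality,
\[
e_j(\vartheta)\le Cr_j^{1-\eta}\ \QQ\big[\mathcal H^3\,\mathsf D^\kappa\,(\#\cR_j)^{1-H/4};\cE\big]^{1/2}\Big(p_0\int g^2\langle w\rangle^{-\kappa}d\nu_j\Big)^{1/2}.
\]
Apply H\"older's inequality to the $\QQ$-integral, with exponents $8/H$, $8/H$ and $(1-H/4)^{-1}$. Since $8\kappa/H<1/8$, Lemma \ref{far} and Proposition \ref{frost} bound it by $Cp_0r_j^{-(1+\eta)(1-H/4)}$. With \eqref{g2}, we obtain
\[
e_j(\vartheta)\le Cp_0\,\gamma(z_0,1)\,r_j^{H/8-2\eta}.
\]
The exponent is positive. Summing over $j$ and using \eqref{d4} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ainf}]
Use half-open dyadic boxes, where generation $m$ has time side $2^{-m}$ and space sides $2^{-\lceil mH\rceil}$. Let $\phi_m$ be the product of the centered triangular probability densities with these half-widths, and put $k_m=\phi_m*\omega$. By doubling, $k_m(z)\asymp r_m^{-N}\omega(\Delta(z,r_m))$.

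A triangular density is the average, with weights $\frac14,\frac12,\frac14$, of three translates of the triangular density of half its width. Hence
\[
k_{m-1}(z)=\EE\,k_m(z+h_m)
\]
for a random vector $h_m$ with $\|h_m\|\le dr_m$. Suppose that $z$ has time coordinate at least $1/2$ and that $m$ exceeds a large constant. The ratio $k_m(z+h_m)/k_{m-1}(z)$ has mean $1$, and is bounded below by doubling. By Proposition \ref{harn}, it differs from $1$ by at most $C\gamma(z,dr_m)$. The linear term of the logarithm has mean zero, so
\begin{equation}\label{log}
\EE\log k_m(z+h_m)\ge\log k_{m-1}(z)-C\gamma(z,dr_m)^2 .
\end{equation}

Let $Q\subset\{t\ge1\}$ be a box of generation $m_0\ge m_1$, where $m_1$ is a large constant. Let $z_Q$ be its center and $\bar k=\omega(Q)/|Q|$. Take $U_{m_0}$ uniform on $\Delta(z_Q,C_1r_{m_0})$, and put $U_m=U_{m-1}+h_m$ with independent steps. The total displacement is at most $Cr_{m_0}$. So for large $C_1$, every $U_m$ lies in $\Delta_Q=\Delta(z_Q,2C_1r_{m_0})$. Its density is at most $C/|Q|$, and at least $c/|Q|$ on $Q$.

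For fixed $l$ and $i$, condition \eqref{carl} gives
\[
\sum_{m>m_0}\int_{\Delta_Q}\av_{\Delta(z,2^ldr_m)}\beta(\cdot,2^idr_m)^2\,dz\le C(1+l+|i|)\,|Q| .
\]
Indeed, Fubini's theorem and \eqref{b1} reduce the terms with $2^{l+|i|}r_m\le r_{m_0}$ to \eqref{carl}, and $\beta$ is bounded in the others. Hence $\sum_{m>m_0}\EE\,\gamma(U_{m-1},dr_m)^2\le C$. Since $k_{m_0}\asymp\bar k$ on $\Delta_Q$, \eqref{log} gives $\EE\log(k_m(U_m)/\bar k)\ge-C$. Also $\EE\,k_m(U_m)=\EE\,k_{m_0}(U_{m_0})\le C\bar k$. It follows that
\[
\av_Q|\log(k_m/\bar k)|\le C\qquad\text{for all }m\ge m_0 .
\]
Let $A\subset Q$ be compact with $|A|=\alpha|Q|>0$. Jensen's inequality gives $\int_Ak_m\ge\alpha e^{-C/\alpha}\omega(Q)$. The measures $k_m\,dz$ converge vaguely to $\omega$, so
\begin{equation}\label{low}
\omega(A)\ge\alpha e^{-C/\alpha}\,\omega(Q).
\end{equation}
By inner regularity this holds for Borel sets. In particular, a set that fills at most half of $Q$ has $\omega$-measure at most $(1-c)\omega(Q)$.

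We finish with the iteration of Coifman and Fefferman \cite{CF}. Let $A$ be relatively open in $Q$. Let $A_i$ be the union of the dyadic boxes in $Q$ in which $A$ has density greater than $2^{-(d+1)i}$, so that $A\subset A_1$. Each box has at most $2^d$ children. Therefore, as long as $2^{-(d+1)(i+1)}\ge|A|/|Q|$, the set $A_i$ fills at most half of each maximal box of $A_{i+1}$. Thus $\omega(A_i)\le(1-c)\omega(A_{i+1})$, and
\[
\omega(A)\le C(|A|/|Q|)^\theta\,\omega(Q).
\]
Outer regularity extends this to Borel sets. A ball as in the theorem with $r=1$ is covered by boundedly many boxes of generation $m_1$ in $\{t\ge1\}$. Doubling and scaling give the stated inequality. Together with \eqref{low} and scaling, it gives the equivalence of the two measures.
\end{proof}

\section{Hitting distributions in Lipschitz domains}

A bounded Lipschitz domain is a bounded connected open set $D$ whose boundary is covered by finitely many open sets $U$, called charts, such that in suitable orthonormal coordinates $D\cap U=\{(x,y):y<\varphi_0(x)\}\cap U$ for a Lipschitz function $\varphi_0$ on $\R^n$. When $d=1$, $\sigma$ is counting measure.

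\begin{theorem}\label{main}
Let $H\in(0,1)$ and $d\ge1$. Let $D\subset\R^d$ be a bounded Lipschitz domain, let $x_0\in D$, and let $f$ be admissible. Put $X=x_0+B^H+f$ and $\tau=\inf\{t\ge0:X_t\notin D\}$. There is $q>1$ such that:
\begin{itemize}
\item[i)] the law of $(\tau,X_\tau)$ is equivalent to $dt\otimes\sigma$ on $(0,\infty)\times\partial D$, with density in $L^q(dt\otimes\sigma)$;
\item[ii)] the law of $X_\tau$ is equivalent to $\sigma$, with density in $L^q(\sigma)$.
\end{itemize}
\end{theorem}

The following lemma absorbs the drift into the boundary. For $s\ge0$, let $f_s=(f_s',f_s^d)$ be the even $2$-periodic function equal to $f(s+\cdot)-f(s)$ on $[0,1]$. As before, the prime denotes the first $n$ coordinates.

\begin{lemma}\label{reg}
Let $\varphi_0$ be Lipschitz and let $f$ be admissible. Then
\[
\varphi(t,x)=\varphi_0(x+f_s'(t))-f_s^d(t)
\]
is Lipschitz for the parabolic metric and regular, uniformly in $s$.
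\end{lemma}

\begin{proof}
Condition \eqref{adm} bounds the mean oscillation of $f$ on $I$ by $C|I|^H$. By Campanato's criterion $f_s$ is $H$-H\"older, so $\varphi$ is Lipschitz. The map folding $\R$ onto $[0,1]$ does not increase distances, and $f_s$ is bounded. Hence $f_s$ satisfies \eqref{adm} over all intervals of $\R$, of any length.

Let $\beta_0$ denote the Euclidean coefficients of $\varphi_0$. Freezing the drift at time $t$ gives
\[
\beta((t,x),r)^2\le C\beta_0(x+f_s'(t),r)^2+Cr^{-2-1/H}\int_{|v-t|^H\le r}|f_s(v)-f_s(t)|^2\,dv .
\]
The first term satisfies \eqref{carl} by Dorronsoro's theorem, applied for each $t$. In the second term, integration against $dr/r$ produces the kernel $|v-t|^{-1-2H}$ of \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Constants may now depend on $D$, $x_0$ and $f$. Fix $s>0$, and choose $k$ with $2^{k+1}\le s<2^{k+2}$. The variable $\xi_k(0)$ enters $B_s-B_0$ with coefficient $-2^{kH}\chi(0)$, and does not affect the increments after time $s$. So the conditional density of $X_s$, given these increments, is positive and at most $Cs^{-Hd}$.

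Fix a chart and let $\varphi$ be as in Lemma \ref{reg}. On the event that $X_s$ is below the graph of $\varphi_0$, let $\tau_s$ be the first later time at which $X$ meets this graph. Let $A$ be a Borel subset of $(s,s+1)\times\operatorname{graph}\varphi_0$. Let $\widehat A$ be its image under $(t,x,y)\mapsto(t-s,\,x-f_s'(t-s))$, so that $|\widehat A|\asymp(dt\otimes\sigma)(A)$. By \eqref{hit},
\begin{equation}\label{transfer}
\PP\{(\tau_s,X_{\tau_s})\in A\}\le Cs^{-Hd}\,\omega_\varphi(\widehat A),
\end{equation}
and the left side is positive whenever the right side is.

\emph{Upper bound.} Let $\eps$ be small. We have $\PP(\tau>1/\eps)\le\PP(X_{1/\eps}\in D)\le C\eps^{Hd}$. By \eqref{osc}, outside a further event of probability at most $C\eps^{Hd}$, we have $\tau\ge2\eps$ and the set $X([\tau-2\eps,\tau])$ lies in one chart. Then $\tau=\tau_s$ for that chart and for some $s\in\eps\mathbb Z\cap[\eps,1/\eps]$ with $\tau-s\in[\eps,2\eps]$.

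For each $s$ and each chart, the relevant part of $\R\times\R^n$ is covered by $C\eps^{-C}$ balls of radius $\eps^H/2$, centered at times at least $\eps$. Each has $\omega_\varphi$-measure at most $C$, by \eqref{d4}. Theorem \ref{ainf} and \eqref{transfer} give, for every Borel set $A\subset(0,\infty)\times\partial D$,
\[
\PP\{(\tau,X_\tau)\in A\}\le C\eps^{Hd}+C\eps^{-C}\big[(dt\otimes\sigma)(A\cap\{t\le1/\eps\})\big]^\theta .
\]
Optimizing in $\eps$, we find $\theta_1\in(0,1)$ such that
\[
\PP\{(\tau,X_\tau)\in A\}\le C\big[(dt\otimes\sigma)(A)\big]^{\theta_1},\qquad\PP\{X_\tau\in F\}\le C\sigma(F)^{\theta_1}.
\]
So both laws have densities. Applied to the sets where the densities exceed $\lambda$, these bounds show that those sets have measure at most $C\lambda^{-1/(1-\theta_1)}$. The densities therefore belong to $L^q$ for $1\le q<1/(1-\theta_1)$.

\emph{Positivity.} Let $A$ have positive measure. We may assume $A\subset(s,s+1)\times(\partial D\cap U)$ for some $s>0$ and some chart $U$. By Theorem \ref{ainf}, the event $\{(\tau_s,X_{\tau_s})\in A\}$ has positive probability. On it there is a rational $s_1\in(s,\tau_s)$ with $X([s_1,\tau_s))\subset D$. Since $D$ is open and connected, there is $\phi\in C_c^\infty((0,s_1);\R^d)$ such that $X+\phi$ stays in $D$ during $[0,s_1]$. We can choose $\phi$ from a fixed countable family. So for some deterministic $\phi$, the exit time and place of $X+\phi$ belong to $A$ with positive probability. This $\phi$ lies in the Cameron--Martin space of $B^H$, and hence $\PP\{(\tau,X_\tau)\in A\}>0$.
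\end{proof}

\section{Sharpness of the regularity of the drift}

Let $\ell$ be positive and continuous on $(0,1]$ and slowly varying at zero, and put $\mathsf w(r)=r^H\ell(r)$. Let $C^{\mathsf w}$ be the class of drifts with $f(0)=0$ and $|f(t)-f(s)|\le C\mathsf w(|t-s|)$ for $0<|t-s|\le1$.

\begin{theorem}\label{sharp}
Let $H\in(0,1)$ and $d\ge1$.
\begin{itemize}
\item[i)] If \eqref{dini} holds, every $f\in C^{\mathsf w}$ is admissible, so Theorem \ref{main} applies.
\item[ii)] If \eqref{dini} fails, there is an $H$-H\"older drift $f\in C^{\mathsf w}$ such that the exit time of $B^H+f$ from $(-1,1)^d$ has a law singular with respect to Lebesgue measure.
\end{itemize}
\end{theorem}

\begin{proof}
Part i) is immediate from \eqref{adm}. For ii) we use a lacunary series, in the spirit of the Brownian examples in \cite{KW,LS}. Replace $\ell$ by $\min(1,\ell)$. The integral still diverges: otherwise slow variation would give $\ell(r)\to0$, and \eqref{dini} would hold.

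Choose a smooth function $P$ with $|P|\le1$, $P(t+1/2)=-P(t)$, and $P=1$ on $[0,1/4]$. Let $m$ be a large power of $2$, and put $\ell_k=\ell(m^{-k})$. Then $\sum\ell_k^2=\infty$. Choose $k_0$ so that $1/2\le\ell_{k+1}/\ell_k\le2$ for $k\ge k_0$, and define
\[
\Phi(t)=\sum_{k\ge k_0}\ell_km^{-kH}P(m^kt).
\]
Splitting the sum where $m^k|t-s|$ passes $1$ shows that $\Phi$ has modulus $C\mathsf w$. It also shows that $\Phi$ has an $H$-H\"older constant independent of $m$. We apply Section 3 in dimension one to $\varphi=\Phi$, so the constants below do not depend on $m$. We claim that $\omega=\omega_\Phi$ is singular.

Work in a fixed compact interval of positive times, with $k$ large. Put $r=m^{-kH}$, $h=m^{-k}/2$ and $I=[a,b]=m^{-k}[i,i+1/4]$, where $i$ is an integer. The terms of index greater than $k$ have period $h$. Hence
\[
u=\Phi(\cdot+h)-\Phi=-2\ell_kr\,P(m^k\cdot)+u_1,\qquad\|u_1\|_\infty\le Cm^{H-1}\ell_kr .
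\]
By \eqref{env},
\begin{equation}\label{diff}
\omega_{\Phi+u}(I)-\omega(I)=\int_0^1\EE\big[u(T^\vartheta(a))-u(T^\vartheta(b))\big]\,d\vartheta .
\end{equation}
The difference inside the expectation vanishes unless $T^\vartheta(b)>a$. By \eqref{d3}, this event has probability at most $Cp(a,r)$. On it $P(m^kT^\vartheta(b))=1$, so the main term of $u$ gives a nonnegative contribution. That contribution equals $4\ell_kr$ if also $T^\vartheta(a)\in I-h$. We have
\[
\PP\{T^\vartheta(a)\in I-h,\ T^\vartheta(b)>a\}\ge c\,p(a,r).
\]
To see this, let $s_1$ and $s_2$ be the midpoints of $I-h$ and $I$, and let $2^j=m^{-k}/16$. By \eqref{d2}, with probability at least $c\,p(a,r)$ we have $G_a\le r$ for the graph $\Phi+\vartheta u$, and $\Theta(\cdot,r)\le C$ at $a$, $s_1$ and $s_2$. Increase $\xi_j(s_1)$ by a large constant, and $\xi_j(s_2)$ by a still larger one. The two bumps are supported in $I-h$ and in $I$, so the shifted path lies in the required event. Then apply \eqref{shift}.

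By \eqref{d4}, the quantity \eqref{diff} is therefore at least $(c-Cm^{H-1})\ell_k\,\omega(I)$. By part ii) of Lemma \ref{far}, $\omega(I+h)$ differs from $\omega_{\Phi+u}(I)$ by at most $C(r/a^H)^{1/8}\omega(I)$. Since $\ell_k\ge2^{k_0-k}\ell_{k_0}$, we have $r^{1/8}=o(\ell_k)$ when $m$ is large. Fixing $m$ large, we conclude that for all large $k$,
\[
\omega(I+h)\ge(1+c\ell_k)\,\omega(I).
\]

Both $I$ and $I+h$ are unions of $m/4$ children of the $m$-adic interval $m^{-k}[i,i+1)$, up to endpoints, which carry no mass. By doubling, the normalized masses of the $m$ children are at total variation distance at least $c\ell_k$ from the uniform distribution. Their Hellinger affinity with the uniform distribution is thus at most $1-c\ell_k^2$. Fix an $m$-adic interval $I_0$ away from zero, and put $\mathsf h_k=\sum\sqrt{\omega(I')|I'|}$, summed over its subintervals $I'$ of generation $k$. For large $k$ we have $\mathsf h_{k+1}\le(1-c\ell_k^2)\mathsf h_k$, so $\mathsf h_k\to0$. By Cauchy--Schwarz, $\int_{I_0}\sqrt{d\omega_{\rm ac}/dt}\,dt\le\mathsf h_k$. Hence $\omega$ is singular.

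The same proof applies to $-\Phi$, after shifting the intervals by half a period. It also applies when the running maximum starts at any time $s$ instead of $0$. Take $f=(\Phi-\Phi(0))(1,\dots,1)$. On $\{\tau>s\}$, the exit time from the cube is the first time after $s$ at which one of the coordinates reaches $1$ or $-1$. As in \eqref{transfer}, its law on $(s,\infty)$ is absolutely continuous with respect to the sum of the hitting measures of $\Phi$ and $-\Phi$ started at time $s$. These are singular. Letting $s\downarrow0$ along a sequence finishes the proof.
\end{proof}

\begin{remark}
Two further facts are known for $H=1/2$ and are not proved here for other $H$. Without drift, one can take $q=2$ in part ii) of Theorem \ref{main} \cite{Dah}. Also, \eqref{carl} is necessary for the $A_\infty$ property of the caloric measure of an individual graph \cite{BHMN}. Theorem \ref{sharp} proves necessity for moduli of continuity.
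\end{remark}

\end{document}
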